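\documentclass[11pt]{article}

\title{Degree three is enough for the Hamiltonicity of expanders of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}[lemma]{Definition}
\newtheorem{clm}{Claim}
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\done}{\hfill$\Box$\medskip}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every $d\geq 3$ and $\varepsilon>0$, every $d$-regular graph with two-sided spectral gap $\varepsilon$ and girth at least a constant $g(d,\varepsilon)$ is Hamiltonian. The same holds for bipartite expanders, and for irregular expanders of bounded degree that have a strictly fractional $2$-factor.
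\end{abstract}

\section{Introduction and main results}\label{sec-intro}

A recurring lesson of random graph theory is that a Hamilton cycle is present unless vertices of low degree forbid it.

Koml\'os and Szemer\'edi \cite{KS83} and Bollob\'as \cite{B84} showed that Hamiltonicity and minimum degree two have the same threshold in $G(n,p)$. The two hitting times in the random graph process also typically coincide \cite{AKS,B84}. Alon and Krivelevich \cite{AK} proved that even the probabilities of failing the two properties are asymptotically equal, for all $p$.

Once low degrees are ruled out, very few edges are needed. Robinson and Wormald \cite{RW} proved that a random $d$-regular graph is asymptotically almost surely Hamiltonian for every fixed $d\geq 3$. For random graphs conditioned on their minimum degree, see \cite{An,AF}.

One would like to know which deterministic properties of random graphs are responsible for this. Krivelevich and Sudakov \cite{KS03} conjectured that a $d$-regular graph is Hamiltonian whenever its non-trivial eigenvalues are at most $d/C$ in absolute value, for a large absolute constant $C$. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS} proved this conjecture. A resilient version appears in \cite{DKL}. Brada\v{c} and Janzer \cite{BJ} treated much weaker expanders, of at least polylogarithmic degree; see also \cite{LT}.

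These theorems need a large degree, and the one of \cite{DMMPS} also needs very strong expansion. They say nothing about cubic graphs, even Ramanujan ones. We remove both requirements, assuming instead that there are no short cycles.

Call a connected graph an \emph{$\varepsilon$-expander} if every eigenvalue of its simple random walk, other than $\pm1$, has absolute value at most $1-\varepsilon$. Bipartite graphs are allowed.

\begin{thm}\label{main-thm}
For every $d\geq 3$ and $\varepsilon>0$ there is $g$ such that every $d$-regular $\varepsilon$-expander of girth at least $g$ is Hamiltonian.
\end{thm}

The bound $g$ does not depend on the number of vertices. Already for $d=3$, neither assumption can be dropped: a cubic expander may have a bridge, and Kochol \cite{Ko} constructed snarks of arbitrarily large girth.

A conjecture attributed to Thomassen states that every cubic graph of sufficiently large cyclic edge-connectivity is Hamiltonian. Such graphs have large girth, so Theorem \ref{main-thm} confirms the conjecture for $\varepsilon$-expanders. It also gives Hamilton cycles in the classical algebraic expanders of every degree $d\geq3$; see Section \ref{sec-cayley}.

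Regularity is needed only to exclude obstacles coming from the degrees. A Hamiltonian graph has edge weights in $[0,1]$ that sum to $2$ at every vertex. We show that a strict form of this necessary condition suffices.

\begin{thm}\label{general-thm}
For every $d\geq3$ and $\varepsilon,\eta>0$ there is $g$ such that the following holds. Let $G$ be an $\varepsilon$-expander with maximum degree at most $d$ and girth at least $g$. If there are edge weights $x_e\in[\eta,1-\eta]$ that sum to $2$ at every vertex, then $G$ is Hamiltonian.
\end{thm}

Such weights force $\delta(G)\geq3$. Taking $x_e=2/d$ gives Theorem \ref{main-thm}.

Section \ref{sec-defs} collects definitions and tools, and Section \ref{sec-proof} contains the proof of Theorem \ref{general-thm}. The applications are in Section \ref{sec-cayley}.

Several ingredients have earlier sources. The local lemma is used to route random walks in \cite{BFU}, to exclude small dense sets in \cite{BL}, and to find spanning expanders of large girth in \cite{BFK}. Growing and retracting trees follows \cite{FFP,DKN}. The idea of reserving gadgets that reconnect paths at the very end is taken from the sorting network arguments of \cite{HMMP,DMMPS}.

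\section{Notation, definitions and auxiliary results}\label{sec-defs}

Logarithms are natural, and we omit rounding where it is immaterial. We use the following notation.
\begin{itemize}
\item $N^+(X)$, $N^-(X)$: the sets of out- and in-neighbours of $X$ in a digraph. They may meet $X$.
\item $\|\cdot\|$: the spectral norm. $J$ is the all-ones matrix, and $P_Y$ is the restriction of a matrix $P$ to $Y\times Y$.
\item $\Phi(S)=\sum_{x\in S,\,y\notin S}P(x,y)$, for a doubly stochastic matrix $P$ on a set $\Omega$. Note that $\Phi(S)=\Phi(\Omega\setminus S)$.
\end{itemize}
A non-backtracking walk that is shorter than the girth is a path. Two paths whose total length is less than the girth intersect in a subpath, if at all. We use both facts freely.

\subsection{Random walks}

A doubly stochastic matrix $P$ on $\Omega$ has \emph{gap $\gamma$} if $\|P-J/|\Omega|\|\leq1-\gamma$. In that case every entry of $P^j$ is within $(1-\gamma)^j$ of $1/|\Omega|$.

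\begin{lemma}\label{cheeger}
Let $P$ be doubly stochastic and let $0<\phi\leq1$.
\begin{enumerate}
\item If $\Phi(S)\geq\phi|S|$ whenever $|S|\leq|\Omega|/2$, then the lazy matrix $(I+P)/2$ has gap $\phi^2/8$.
\item If $\Phi(S)\geq\phi|S|$ for all $S\subseteq Y$, then $\|P_Y^j\|\leq c^{-1}e^{-cj}$ for all $j$, where $c=c(\phi)>0$.
\end{enumerate}
\end{lemma}

\Proof Cheeger's inequality \cite{LS} for $(P+P^T)/2$ gives $\langle f,Pf\rangle\leq(1-\phi^2/2)\|f\|^2$. This holds for $f$ of mean zero in the first case, and for $f$ supported on $Y$ in the second. Expanding $\|f+Pf\|^2$ proves the first item. For the second, put $z=1+\phi^2/2$. The matrix $\sum_jz^jP_Y^j=(I-zP_Y)^{-1}$ has norm at most $4/\phi^4$, and it dominates each summand entrywise.\done

The next lemma follows by summing over the steps between times $a$ and $a+t$.

\begin{lemma}\label{bridge}
Suppose that all entries of $P^t$ lie between $1/(2|\Omega|)$ and $2/|\Omega|$. Let $X_0,\dots,X_{3t}$ be a $P$-walk from $x$ conditioned to end at $y$. Given two times, choose $a\in\{0,t,2t\}$ so that neither lies strictly between $a$ and $a+t$. Then the joint law of $(X_0,\dots,X_a)$ and $(X_{3t},\dots,X_{a+t})$ is at most $4$ times that of a $P$-walk from $x$ and an independent $P^T$-walk from $y$.
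\end{lemma}

\subsection{Graph theory}

\begin{defi}
A \emph{switching graph} is a graph with all degrees $2$ or $3$, together with disjoint even cycles, called \emph{blocks}, that cover exactly the vertices of degree $3$. The edges outside the blocks are \emph{rails}. A \emph{setting} of a block is one of its two perfect matchings.
\end{defi}

The rails together with one setting of each block form a $2$-factor.

A \emph{state} is an oriented rail. Put $K(e,f)=1$ if the state $f$ continues the state $e$ through a vertex of degree $2$. Put $K(e,f)=1/2$ if a block edge joins the head of $e$ to the tail of $f$, and let all other entries be $0$. The matrix $K$ is doubly stochastic, and we view a $K$-walk as a walk in the graph.

Two rails are \emph{adjacent} if they share a vertex or are joined by a block edge. Adjacency \emph{lifts} to states: each orientation of one rail is joined to an orientation of the other by a transition of $K$, in one of the two directions.

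\begin{lemma}\label{hall}
Let $A,B$ be sets of $k\geq10$ vertices in a digraph of maximum degree at most $\Delta$. Suppose that $|N^+(X)\cap B|\geq1.1|X|$ for all $X\subseteq A$ with $|X|\leq0.6k$, and that $|N^-(X)\cap A|\geq1.1|X|$ for all such $X\subseteq B$. Then there is a perfect matching from $A$ to $B$. If $A=B$, then some doubly stochastic matrix on $A$ has gap $\gamma(\Delta)>0$ and has its off-diagonal entries supported on arcs.
\end{lemma}

\Proof For $X\subseteq A$ put $Y=B\setminus N^+(X)$. Either $|X|\leq0.6k$ and $|B\setminus Y|\geq1.1|X|$, or $|Y|\leq0.6k$ and $|A\setminus X|\geq1.1|Y|$. So Hall's condition holds, even if the two sides carry vertex weights in $[1/1.1,1]$ with equal totals. We may therefore give every arc from $A$ to $B$ weight $1/(11\Delta)$, and complete this to a fractional perfect matching. Now apply Lemma \ref{cheeger}.\done

The following lemma is essentially due to Feldman, Friedman and Pippenger \cite{FFP}. Consider a bipartite graph between a set of \emph{ports} and a set $W$, in which every set $X$ of at most $2m$ ports has $|N(X)|\geq50|X|$. An \emph{allocation} is a set $U\subseteq W$ with each element assigned to an adjacent port. The \emph{load} of a port is the number of elements assigned to it. The allocation is \emph{good} if, for all $X$ with $|X|\leq2m$,
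\[
|N(X)\setminus U|\geq\sum_{x\in X}\bigl(2-\mathrm{load}(x)\bigr).
\]

\begin{lemma}\label{ffp}
The empty allocation is good, and removing elements preserves goodness. If an allocation with $|U|<48m$ is good and $\mathrm{load}(x)\leq1$, then a new element can be assigned to $x$ so that it stays good.
\end{lemma}

\Proof Only the last statement needs proof. Call $X$ tight if equality holds. Tight sets have size less than $m$. The difference of the two sides is submodular, so a union of tight sets is tight. Let $X_0$ be the union of the tight sets that do not contain $x$. The inequality for $X_0\cup\{x\}$ shows that $x$ has a neighbour outside $U\cup N(X_0)$. Assign this neighbour to $x$.\done

We also need two known theorems.

\begin{lemma}\label{edmonds}
{\em (Edmonds \cite{Ed})} Let weights $x_e\in[0,1]$ sum to $2$ at every vertex. Suppose that $\sum_{e\in C\setminus A}x_e+\sum_{e\in A}(1-x_e)\geq1$ for every edge cut $C$ and every $A\subseteq C$ of odd size. Then the graph has a $2$-factor.
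\end{lemma}

\begin{lemma}\label{haxell}
{\em (Haxell \cite{Ha})} In a graph of maximum degree $\Delta\geq1$, any family of disjoint vertex sets of size at least $2\Delta$ has an independent transversal.
\end{lemma}

\subsection{General auxiliary results}

\begin{lemma}\label{mcd}
{\em (McDiarmid \cite{McD})} Let $f$ be a function of independent variables that changes by at most $c_i$ when the $i$-th variable changes. Then $Pr(|f-\mathbb{E}f|\geq t)\leq2\exp(-2t^2/\sum c_i^2)$.
\end{lemma}

\begin{lemma}\label{lll}
Consider finitely many events, each event $A$ being determined by $|A|\geq1$ variables from an independent family. Suppose that for some $0<\theta\leq1$ and for every variable,
\[
\sum_{A\text{ involving this variable}}Pr(A)e^{\theta|A|}\leq\theta/2.
\]
Then with positive probability no event occurs.
\end{lemma}

\Proof Apply the Lov\'asz Local Lemma \cite{EL} with $x_A=Pr(A)e^{\theta|A|}$. The product of $1-x_B\geq e^{-2x_B}$, over all $B$ that share a variable with $A$, is at least $e^{-\theta|A|}$.\done

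\section{Proof of main theorem}\label{sec-proof}

Let $G$ be as in Theorem \ref{general-thm}. Let $n$ be its number of vertices, and put $L=\log n$. Constants may depend on $d,\varepsilon,\eta$ and on earlier constants, but not on $n$. The girth is assumed to be large in terms of all of them, and hence so is $n$.

The proof has four parts.
\begin{itemize}
\item {\bf Networks.} In Section \ref{subsec-net} we fix a $2$-factor and find a sparse system of alternating paths that behaves like a very strong directed expander.
\item {\bf Raising the girth.} In Section \ref{subsec-girth} we alter the $2$-factor at random, so that its union with such a system has girth larger than $L^{0.9}$.
\item {\bf Building the blocks.} In Section \ref{subsec-blocks} we find short alternating cycles that form a rapidly mixing switching graph.
\item {\bf Choosing the settings.} In Section \ref{subsec-settings} we show that some choice of settings gives a Hamilton cycle.
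\end{itemize}

\subsection{Networks}\label{subsec-net}

Let $F$ be a $2$-factor of $G$. A walk is \emph{alternating} if its edges lie alternately in $F$ and outside $F$. Such a walk is non-backtracking.

\begin{defi}
A \emph{network} for $F$ is a digraph whose vertices, called \emph{nodes}, are oriented edges of $F$. Every arc $t\to t'$ has a \emph{route}, which is an alternating path with first edge $t$ and last edge $t'$.

The network is \emph{$\gamma$-mixing} if it has at least $\gamma n$ nodes, and some doubly stochastic matrix with gap $\gamma$ has its off-diagonal entries supported on arcs.

It is \emph{$R$-separated} if the following are at distance at least $R$ in $G$: any two nodes; any route and any node other than its ends; and the routes of any two arcs with no common end.
\end{defi}

Gluing routes along their common nodes gives a route to every directed walk. In a $1$-separated network with routes of bounded length, disjoint directed paths and cycles have vertex-disjoint routes, and these are alternating paths and cycles. Indeed, two consecutive routes form a path because the girth is large, and all other pairs of routes are disjoint.

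\begin{lemma}\label{base}
For some constant $\gamma>0$, the graph $G$ has a $2$-factor $F$ and a $\gamma$-mixing network for $F$ with routes of length $3$, such that every path of length $2$ in $F$ traverses some node forwards.
\end{lemma}

\Proof Let $\tilde G$ be $G$ if $G$ is bipartite, and its bipartite double cover otherwise. In both $G$ and $\tilde G$, a set $U$ of at most half the vertices sends at least $\varepsilon|U|/2$ edges to its complement.

The condition of Lemma \ref{edmonds} clearly holds for cuts with at least $1/\eta$ edges. The smaller side $U$ of any other cut has bounded size, so it spans a forest. The degree equations at $U$ are then totally unimodular. Hence, on the edges meeting $U$, the vector $x$ is a convex combination of $0/1$ solutions of these equations. Each such solution uses an even number of edges of the cut, and so satisfies the inequality. Thus $F$ exists.

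The nodes are all oriented edges of $F$, or, if $G$ is bipartite, those oriented from the first class to the second. They correspond to the edges of the lift $\tilde F$ of $F$ to $\tilde G$. There is an arc $(u,v)\to(u',v')$ whenever $vu'\in E(G)\setminus F$.

Put $y_e=1-x_e$ on $F$, and $y_e=x_e$ outside $F$. At a vertex $v$ the two kinds of edges have the same total weight $y_v\leq2$. Give the above arc the weight $y_{uv}y_{vu'}y_{u'v'}/(y_vy_{u'})\geq\eta^3/4$. The node $(u,v)$ then has in-weight and out-weight $y_{uv}$, so filling in the diagonal gives a doubly stochastic matrix.

Let $S$ contain at most half the nodes, and let $b$ arcs join $S$ to its complement in either direction. Call a vertex of $\tilde G$ full, mixed or empty if two, one or none of its $\tilde F$-edges are in $S$. An edge outside $\tilde F$ gives one of the $b$ arcs unless its ends are both full or both empty. Every vertex lies on such an edge, so at most $2b$ vertices are mixed. The set of full vertices therefore has size between $|S|-b$ and $|S|$, and at most $3b$ edges leave it. Thus $3b\geq\varepsilon(|S|-b)/2$, and Lemma \ref{cheeger} applies.\done

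Fix the absolute constants $\beta=10^{-8}$, $D=10^{18}$ and $\Delta=1000D$. The next lemma will be used three times.

\begin{lemma}\label{thin}
For all $\gamma,\kappa,R$ there are constants $s,r_0,\kappa'$ and $\gamma'>0$ with the following property. Let $\cM$ be a $\gamma$-mixing network with routes of length at most $\kappa$. Let its node set $\Omega$ be partitioned into \emph{groups} of size at most $6s$, and let $T_0\subseteq\Omega$ consist of nodes at pairwise distance at least $r_0$.

Then there is an $R$-separated network with node set $T=T_0\cup T_1\cup T_2\cup T_3\subseteq\Omega$, the union being disjoint, whose routes are routes of directed paths of $\cM$ and have length at most $\kappa'$. With $m=\beta|T|$, it satisfies the following for $i=1,2,3$.
\begin{itemize}
\item[{\bf (P1)}] Every node lies on at most $\Delta$ arcs. Also $|T|\geq\gamma'n$, $|T_0|\leq m$ and $|T_i|\geq|T|/4$.
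\item[{\bf (P2)}] $|N^\pm(X)\cap T_i|\geq100|X|$ for all $X\subseteq T$ with $|X|\leq m$.
\item[{\bf (P3)}] Any $X\subseteq T$ and $Y\subseteq T_i$ of size at least $m$ are joined by arcs in both directions.
\item[{\bf (P4)}] If $T_0=\emptyset$, then every group of size at least $s$ contains at least $10$ nodes of $T_i$.
\item[{\bf (P5)}] Let the \emph{offset} of two nodes be $0$ if they are in the same group, and their distance in $G$ otherwise. Take a cyclic sequence of $1\leq j\leq L^{0.95}$ distinct arcs, each traversed in an arbitrary direction. Then the offsets from the end of each arc to the start of the next sum to more than $j$.
\end{itemize}
\end{lemma}

\Proof Let $P$ be the matrix of $\cM$. A $P$-walk has a route, obtained by ignoring the steps on which it stays put. Everything said about $P$ is also meant for $P^T$, whose walks are read backwards.

Let $r$ be a large constant. In this proof $o(1)$ refers to $r\to\infty$, and $O(\cdot)$ may depend on $d,\gamma,\kappa,R$. Put $\rho=d^{-2r}$ and $s=\rho^{-5}$. Let $k=O(r)$ be least such that $(1-\gamma)^k\leq\rho^{10}$, and put $\kappa'=2k\kappa$ and $r_0=10(k\kappa+r)$. For $j\geq k$ the entries of $P^j$ are at most $2\rho^{10}$.

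\medskip\noindent\emph{Choosing the nodes.} Independently, give each node outside $T_0$ the label $i\in\{1,2,3\}$ with probability $\rho$ for each $i$, and otherwise no label. A node is \emph{occupied} if it is labelled or lies in $T_0$. Let $T_i$ consist of the nodes with label $i$ that have no other occupied node within distance $r$. A walk of $2k$ steps is \emph{$i$-good} if its last node has label $i$, and no other occupied node is within distance $r$ of the route of its last $k$ steps.

For each $i$ and each $x\in\Omega$, consider the following functions of the labels:
\begin{enumerate}
\item the probability that a $k$-step walk from $x$ ends at a node with label $i$;
\item the probability that a $2k$-step walk from $x$ is $i$-good;
\item if $T_0=\emptyset$, the proportion of nodes of $T_i$ in a given group of size at least $s$.
\end{enumerate}
At most $\rho^{-0.6}$ nodes lie within distance $r$ of a route of $k$ steps. The last $k$ steps of a $2k$-step walk come within distance $r$ of a given node with probability at most $\rho^9$. For a given $x$, at most one node of $T_0$ is relevant. Hence each function has expectation $(1\pm\rho^{0.3})\rho$.

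The constants in Lemma \ref{mcd} can be taken to be at most $\rho^4$, with sum at most $\rho^{-0.6}$. So each function lies outside $(1\pm\rho^{0.1})\rho$ with probability at most $e^{-1/\rho}$. Each function depends on $e^{O(r)}$ labels, and each label affects $e^{O(r)}$ functions. By Lemma \ref{lll} we can fix the labels so that all the functions lie in $(1\pm\rho^{0.1})\rho$.

This gives (P4). Averaging over $x$ gives $|T_i|=(1+o(1))\rho|\Omega|$ and $|T_0|\leq2\rho^{10}|\Omega|$. We record two further estimates, valid for every starting node.
\begin{itemize}
\item[(a)] A walk of at least $k$ steps ends in $T$ with probability at most $4\rho$.
\item[(b)] If $j_0\kappa+z\leq r/3$, then a walk of at least $j_0$ steps ends within distance $z$ of $T$ with probability $O(d^z(1-\gamma)^{j_0})$.
\end{itemize}
For (b), note that the last $j_0$ steps can come that close to only one node of $T$.

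\medskip\noindent\emph{Choosing the arcs.} For every $t\in T$ and every $i$, take $D$ independent $P$-walks from $t$ conditioned to be $i$-good, and $D$ such $P^T$-walks. These are our variables, and each gives an arc with a route.

A walk whose unconditioned probability is $p$ is chosen at most $4Dp/\rho$ times in expectation. So the expected numbers of arcs between pairs of nodes are bounded by the symmetric matrix
\[
A=\frac{4D}{\rho}\left(P^{2k}+(P^{2k})^T\right)_T=\frac{8D}{\rho|\Omega|}J+E,\qquad\|E\|\leq8D\rho^{19}.
\]
By (a), its row sums are at most $32D$. We apply Lemma \ref{lll} with $\theta=1/D$, and show that each of the following kinds of events contributes at most $\theta/20$ to the sum for a variable at $t$.

\begin{itemize}
\item[{\bf (B1).}] \emph{The route of the first $k$ steps of a walk from $t$ comes within distance $\sqrt r$ of $T\setminus\{t\}$.} The law of these steps is at most twice the unconditioned law. The event cannot happen during the first $r/(4\kappa)$ steps. Afterwards (b) applies with $z=\sqrt r+\kappa$. So its probability is $o(1)$.

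\item[{\bf (B2).}] \emph{Two walks, neither satisfying (B1), have no common end and have routes at distance less than $R$.} Fix the first walk $W$. The second must pass, at some time $j$, through one of $O(k)$ nodes $v$ that are at distance at least $\sqrt r/2$ from all nodes of $T$ except the ends of $W$. For given $v$ and $j$, the expected number of such walks is at most
\[
\frac{4D}{\rho}\sum_{t'}P^j(t',v)\sum_{t''}P^{2k-j}(v,t''),
\]
where $t',t''$ range over $T$ without the ends of $W$. One of the two sums is at most $4\rho$ by (a). The other either vanishes or has at least $\sqrt r/(3\kappa)$ steps, and is then $e^{-\Omega(\sqrt r)}$ by (b). The total is $O(k^2)e^{-\Omega(\sqrt r)}=o(1)$.
\end{itemize}

In the next three kinds, an event prescribes the ends of several distinct variables. We use $e^\theta\leq2$ and sum over all such patterns that contain $t$.

\begin{itemize}
\item[{\bf (B3).}] \emph{A star with $\Delta$ arcs.} The contribution is at most $(\Delta+1)(64eD/\Delta)^\Delta$.

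\item[{\bf (B4).}] \emph{A tree on $z\leq101m$ nodes, with $Dz/200$ further arcs on the same nodes.} The trees have total weight at most $(128D)^z$. The entries of $A$ on any $z$ nodes sum to at most $3300\beta Dz$. So the further arcs have total weight at most $(200e\cdot3300\beta)^{Dz/200}\leq8^{-Dz/200}$. The contribution is at most $\sum_{z\geq1}(256D\cdot4^{-D/200})^z$.

\item[{\bf (B5).}] \emph{A sequence violating (P5).} There are at most $4^j$ choices of the offsets $z_1,\dots,z_j$. Let $\Gamma_z$ be the indicator matrix of pairs at offset $z$; its row sums are at most $48sd^{z+1}$. The weight is at most the $(t,t)$ entry of $A\Gamma_{z_1}\cdots A\Gamma_{z_j}$. Expand each $A$ into its two summands. The term with no $J$ is at most $(48sd^2\|E\|)^j$. The other terms sum to at most $C^j/n$, for a constant $C$. Since $s\|E\|=o(1)$ and $j\leq L^{0.95}$, the contribution is $o(1)$.

\item[{\bf (B6).}] \emph{A pair $X,Y$ violating (P3).} We have $\sum_{x\in X}P^{2k}(x,Y)\geq|X||Y|/|\Omega|-\rho^{20}|T|$. For each $x$, the walks that end in $Y$ but are not $i$-good have probability at most $2\rho^{1.1}$. So the expected number of walks from $X$ that end in $Y$ is at least $D\beta^2|T|/2=50|T|$. The event has probability at most $e^{-50|T|}$. There are at most $6\cdot4^{|T|}$ such events, and each involves at most $6D|T|$ variables.
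\end{itemize}

Choose the walks so that none of these events occurs. Avoiding (B1) and (B2) gives $R$-separation. Avoiding (B3), (B5) and (B6) gives (P1), (P5) and (P3). If $X$ violated (P2), then $X$ and its neighbours in $T_i$ would form a set of $z\leq101|X|$ nodes spanning at least $Dz/101$ arcs. Some component of this set would contain a pattern of kind (B4).\done

By (P1)--(P3), Lemma \ref{hall} applies to any two sets of equal size, each consisting of $T_i$ and at most $m$ further nodes.

\subsection{Raising the girth}\label{subsec-girth}

\begin{lemma}\label{raise}
There are a constant $h$, a $2$-factor $F^*$, and a $1$-separated network $\cN^*$ for $F^*$ that has routes of bounded length and satisfies (P1)--(P3) with $T_0=\emptyset$, such that:
\begin{itemize}
\item[{\bf (Q1)}] the union $G^*$ of $F^*$ and the routes of $\cN^*$ has girth larger than $L^{0.9}$;
\item[{\bf (Q2)}] every path of length $h$ in $F^*$, read in either direction, traverses forwards some node in the first class of $\cN^*$.
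\end{itemize}
\end{lemma}

\Proof Start with $F$ and the network of Lemma \ref{base}, and apply Lemma \ref{thin} with $R=1$ and $T_0=\emptyset$. To define the groups, split the cycles of $F$ into \emph{intervals} of between $3s$ and $6s$ edges. The nodes that point along an interval in a given direction form a group. We obtain a network $\cN$ with classes $T_1,T_2,T_3$ and routes of length at most $\kappa_1$.

By Lemma \ref{hall}, $\cN[T_1]$ has a spanning collection $\sigma$ of disjoint directed cycles. Together with $F$, their routes form a switching graph in which these routes are the blocks. Let $K$ be its matrix.

\begin{clm}\label{decay}
For some constant $c_1>0$, every set $Y$ of at most $\exp(L^{0.92})$ states satisfies $\|K_Y^j\|\leq c_1^{-1}e^{-c_1j}$ for all $j$.
\end{clm}

\Proof Let $S$ be a set of at most $\exp(L^{0.92})$ rails, and let $b$ adjacent pairs have exactly one rail in $S$. Let $z\geq|S|/(6s)$ be the number of intervals that contain a rail of $S$.

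By (P5), contracting the groups of $\cN$ gives a multigraph with no cycle of length at most $L^{0.95}$. A multigraph with $y$ vertices and $2y$ edges has a cycle of length $O(\log y)$. So our $2z$ groups span fewer than $4z$ arcs. By (P4), at least $16z$ arcs of $\sigma$ lead from our intervals to other intervals.

At most $b$ of our intervals contain a rail outside $S$, and at most $12sb$ of these arcs start in them. The route of each remaining arc contains an edge joining a rail of $S$ to a rail outside $S$. An edge lies on at most two of these routes. Hence $16z\leq(12s+2)b$. Lift this bound to states and apply Lemma \ref{cheeger}.\done

\noindent\emph{Two sparser networks.} Let $R_2$ be large in terms of the constants so far. The network $\cN[T_3]$ is mixing by Lemma \ref{hall}. Apply Lemma \ref{thin} to it with $R=R_2$ and $T_0=\emptyset$, and let $s'$ be the new value of $s$.

To define the groups, split the cycles of $F$ into stretches of between $s'$ and $2s'$ intervals. For each stretch and each direction, form a group from $s'$ nodes of $T_3$ that point in this direction; they exist by (P4). All other groups are singletons. Call the resulting network $\cN^*$, and call the nodes of its first class \emph{targets}. For some constant $s_2$, every path of length $s_2$ in $F$ traverses a target forwards.

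Next let $R_3\geq R_2$ be large in terms of $s_2$, and let $r_0\geq3R_3$ be large in terms of $R_3$. Cut the cycles of $\sigma$ into paths of between $k$ and $2k$ nodes, for a large constant $k$. By Lemma \ref{haxell} we can choose one node from each path, so that the chosen set $T_0$ has pairwise distances at least $r_0$. It cuts $\sigma$ into \emph{segments}, whose routes have length at most some constant $M\geq3\kappa_1$.

The network $\cN[T_0\cup T_2]$ is mixing, with a constant that does not depend on $k$. Apply Lemma \ref{thin} to it with $R=R_3$, the set $T_0$ and singleton groups, and call the result $\cN'$.

Let $X'$ and $X^*$ be the unions of the routes of $\cN'$ and of $\cN^*$. Finally, let $h$ be large in terms of all these constants. We may assume that the girth is larger than $2h+2$.

\medskip\noindent\emph{The random $2$-factor.} Switch each segment on or off by an independent fair coin. A node of $T_0$ is a \emph{source} if the segment entering it is on and the segment leaving it is off. In the opposite case it is a \emph{sink}. There are as many sources as sinks.

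Let $T_1'$ be the first class of $\cN'$. Lemma \ref{hall} gives a perfect matching in $\cN'$ from $T_1'$ and the sources to $T_1'$ and the sinks. It contains disjoint directed paths from the sources to the sinks. We call the routes of their arcs \emph{used}. These paths and the segments that are on form disjoint directed cycles of $\cN$.

Let $F^*$ be the symmetric difference of $F$ with the routes of these cycles. It is a $2$-factor. The cycles avoid $T_3$, so $\cN^*$ is also a network for $F^*$. At a block vertex outside $X'$, the $2$-factor $F^*$ contains the rail and one block edge, which is determined by the coin of the segment.

Call a path \emph{straight} if any two of its vertices at distance at most $M$ in $G$ are at the same distance along the path. A \emph{loop} is a straight path of length between $h$ and $L^{0.9}$ whose ends are within distance $M+1$ in $G$.

If (Q1) fails, then $G^*$ contains a loop. Indeed, take a shortest path in $G^*$ of length more than $h$ whose ends are within distance $M$ in $G$, and delete its last edge.

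\begin{clm}\label{outside}
A loop of length $\ell$ has at least $\ell/C_1$ edges outside $X'\cup X^*$, where $C_1$ depends only on $\kappa_1$.
\end{clm}

\Proof Suppose not. The edges of the loop in $X'\cup X^*$ form at most $\ell/C_1+1$ subpaths. Remove $\kappa_1$ edges from both ends of each, and discard those that are too short.

Consider a remaining piece, of length $\ell'$. The arcs of $\cN$ whose routes share an edge with it form a connected subgraph of $\cN$, since intersecting routes have a common node. In this subgraph take a path, ignoring directions, from a node within distance $\kappa_1$ of the start of the piece to a node within distance $\kappa_1$ of its end. By straightness this path has at least $\ell'/(3\kappa_1)$ arcs, and different pieces use different arcs.

Together these paths form a cyclic sequence of $j$ distinct arcs, where $\ell/(4\kappa_1)\leq j=O(\ell)$. Its offsets sum to at most $10\kappa_1(\ell/C_1+1)+M+1$. For large $C_1$ and $h$ this is at most $j$, which contradicts (P5).\done

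If (Q2) fails for a path $Z$, then at most half of the edges of $Z$ lie in $X'$. To see this, consider a subpath of length less than $R_3$. It meets at most $2\Delta$ routes of $\cN'$. Each of its edges in $X'\setminus F$ lies on a used route, or on a block. A used route alternates with respect to $F^*$, so it shares at most one edge with the subpath. An edge of $X'$ on a block is within distance $\kappa_1$ of $T_0$. So the subpath has $O(\Delta+\kappa_1)$ edges in $X'\setminus F$. Since routes alternate with respect to $F$, it has a number of edges in $X'$ that is bounded in terms of $\Delta$ and $\kappa_1$.

\medskip\noindent\emph{The bad events.} We consider two kinds of paths $Z$ in $G$.
\begin{enumerate}
\item Loops. For these put $X=X'\cup X^*$ and $R=R_2$.
\item Oriented paths of length $h$ that traverse no target forwards and have at most half of their edges in $X'$. For these put $X=X'$ and $R=R_3$.
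\end{enumerate}
Both kinds are straight. The \emph{runs} of $Z$ are the components of $Z-V(X)$, with the first and last edges deleted if they are not rails. We ignore components with no edge left.

We keep only those $Z$ whose runs are $K$-walks. Let $E_Z$ be the event that the coins select all block edges on the runs. If (Q1) or (Q2) fails, then some $E_Z$ occurs.

By straightness, $Z$ meets the route of a segment in a subpath. A block edge of a run lies between two rails, so the block edges on the runs belong to different segments. Hence $Pr(E_Z)$ is the product of the $K$-probabilities of the runs.

Let $\ell$ be the length of $Z$. A subpath of length less than $R$ meets at most $4\Delta$ of the routes forming $X$, each in a subpath. So $Z$ can be cut into $O(\ell/R)$ pieces, each of which is a run, a subpath of one route, or a single edge. The runs make at least $\ell/(3C_1)$ steps in total for the first kind, by Claim \ref{outside}, and at least $\ell/5$ for the second. In particular some run contains a whole interval's worth of edges twice over, so $E_Z$ involves at least one coin.

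Record the type and length of each piece, measuring runs in $K$-steps. There are $\exp(O(\ell\log R/R))$ possible records.

Fix a coin and a record. If $E_Z$ involves this coin, then some run contains a state that enters the route of its segment. Fix this state and its position, in $O(M\ell)$ ways, and cut the run there. The sum of $Pr(E_Z)$ over all such $Z$ is then bounded through a product of matrices, one for each piece. A run of $j$ steps gives $K_Y^j$, for a set $Y$ specified below. Every other piece, and every passage between vertices and states, gives a matrix with row and column sums at most $8\Delta+d$.

For loops, let $Y$ be the set of states within distance $\ell$ of the segment. Claim \ref{decay} applies to it. Insert the indicator matrix of pairs of vertices at distance at most $M+1$ between the two ends of the loop. The sum is then at most a diagonal entry of the cyclic product, and so at most the product of the norms. Over all records and positions we get at most
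\[
C(M)\,\ell\exp\left(O\left(\frac{\ell\log R_2}{R_2}\right)-\frac{c_1\ell}{3C_1}\right),
\]
where the implied constant does not depend on $R_2$.

For the second kind, let $Y$ be the set of states that are not targets. From any state, forwards or backwards, the $K$-walk follows $F$ for $s_2$ edges with probability at least $2^{-s_2}$. So all row and column sums of $K_Y^j$ are at most $c_2^{-1}e^{-c_2j}$, where $c_2=c_2(s_2)>0$. The sum is at most a column sum of one product times a row sum of another. We get at most
\[
C(M)\,\ell\exp\left(O\left(\frac{\ell\log R_3}{R_3}\right)-\frac{c_2\ell}{5}\right),
\]
where the implied constant does not depend on $R_3$.

By the choice of $R_2$ and $R_3$, both bounds are at most $C(M)\ell e^{-c\ell}$, for some $0<c<1$ that does not depend on $h$. Each event involves at most $\ell$ coins, and $\ell\geq h$. So Lemma \ref{lll} applies with $\theta=c/2$ once $h$ is large.\done

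\subsection{Building the blocks}\label{subsec-blocks}

For a cubic switching graph $H$, let $\hat H$ be the multigraph obtained by contracting each block to a vertex. A passage of a walk in $\hat H$ through a block is \emph{short} if it enters and leaves at vertices that are adjacent on the block. Otherwise it is \emph{long}. Thus $K$-walks are the walks with only short passages.

\begin{lemma}\label{blocks}
There is a cubic switching graph $H$ on $N$ vertices, $n/L\leq N\leq n$, from which a spanning subgraph of $G$ is obtained by subdividing rails, such that:
\begin{itemize}
\item[{\bf (R1)}] every block has length between $6$ and $L^2$;
\item[{\bf (R2)}] every non-backtracking walk in $\hat H$ with at most $L^{0.3}$ edges and at most two long passages is a path;
\item[{\bf (R3)}] the matrix $K$ satisfies $\Phi(S)\geq|S|/L^4$ for every set $S$ of at most $N/2$ states.
\end{itemize}
\end{lemma}

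\Proof We work in $G^*$ and $\cN^*$. From now on $T_1,T_2,T_3$ and $m=\Theta(n)$ refer to $\cN^*$, and $\kappa$ bounds its route lengths.

Split the cycles of $F^*$ into intervals of length between $L^{0.4}$ and $2L^{0.4}$. By (Q2), each interval contains at least $L^{0.39}$ nodes of $T_1$ in each direction. \emph{Mark} one node of $T_1$ in each interval.

Give each node an out-port and an in-port, adjacent to its out- and in-neighbours in $T_2$ respectively. By (P2), Lemma \ref{ffp} applies. We maintain a good allocation consisting of the nodes of $T_2$ in use. Between steps its size will be $o(n)$. So we can grow binary out- and in-trees of total size up to $32m$ from ports of load zero, and then remove whatever we do not need.

\medskip\noindent\emph{Chains.} Initially every marked node is a directed path of length zero, called a \emph{chain}. Suppose that at least $2n/L^2$ chains have fewer than $L^{0.7}$ arcs. Grow out-trees from the last nodes of $n/L^2$ of them, and in-trees from the first nodes of $n/L^2$ others. Use a depth $O(\log L)$ for which each forest has between $m$ and $2m$ leaves. By (P3) an arc leads from the first set of leaves to the second. This joins two chains into one, and we remove the rest of the forests.

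When this process stops, every chain has at most $3L^{0.7}$ arcs, and the chains have $O(n\log L/L^{0.4})$ nodes in total. Their number $q$ satisfies $n/L^2\leq q=o(n/L)$. For each chain, call the interval of one of its marked nodes its \emph{home}.

\medskip\noindent\emph{Closing a block.} We add $O(q)$ blocks one at a time, each being the route of a directed cycle with $O(L)$ nodes. Put $w_j=L^{0.9-0.04j}$. We maintain the following for $j=0,1,2,3$.
\begin{itemize}
\item[$(*_j)$] Given at most $j$ blocks, every other cycle of $G^*$ has more than $w_j$ edges outside them.
\end{itemize}
Statement $(*_0)$ is (Q1). Let $\dist^*$ be the distance in the graph obtained from $G^*$ by turning each existing block into a clique. A ball of radius $r\geq1$ in this metric has $L^{O(r)}$ vertices.

\begin{clm}\label{close}
Suppose that we are given either one chain, or two unused nodes of $T_1$ at $\dist^*$-distance more than $L^{0.9}$. Then we can add a block through them, using $O(L)$ new nodes of $T_2\cup T_3$, so that all the statements $(*_j)$ are preserved.
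\end{clm}

\Proof We first find a mixing network among the unused nodes of $T_3$. As long as some non-empty set $X$ of at most $m$ remaining nodes has fewer than $2|X|$ remaining out-neighbours, or fewer than $2|X|$ remaining in-neighbours, delete it. Suppose that the sets deleted for one of the two reasons reach total size $m$. At the first such moment their union has at most $8m$ unused neighbours in $T_3$ in that direction, which contradicts (P3).

So at most $2m$ nodes are deleted. Let $W$ be the set of remaining ones. Lemma \ref{hall} gives a doubly stochastic matrix $P$ on $W$ with constant gap. Fix $t=O(L)$ for which Lemma \ref{bridge} applies.

We need one or two \emph{links}, each leading from a prescribed node $x$ to a prescribed node $y$. For all links at once, grow a binary out-tree from $x$ and a binary in-tree to $y$, each with between $2m$ and $4m$ leaves. By (P3), at least half of the leaves of each tree have a neighbour in $W$ in the appropriate direction. Fix one such neighbour for each of these leaves.

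Choose one such leaf in each tree, uniformly and independently. Complete each link by a $P$-walk of $3t$ steps, conditioned to join the two neighbours in $W$. With the prescribed nodes or chain, we get a closed walk of $O(L)$ steps, some of which may stay put.

Consider the process that descends a tree uniformly, steps into $W$ if it can, and then follows $P$ or $P^T$. Let $u\leq L^{0.9}$. From any position, after $u$ or more steps it is at a given node with probability $O(e^{-cu})$, for a constant $c>0$. Indeed, either a third of these steps are taken in the tree, or a third are taken in $W$. Entering $W$ increases the largest probability by a factor of at most $\Delta$, and $P$ does not increase it.

By Lemma \ref{bridge}, the law of any two positions on the links is at most a constant times their law under independent processes of this kind. Put $u_j=w_jL^{0.02}$. Two positions of the closed walk are therefore within $\dist^*$-distance $3w_j$ with probability at most $L^{O(w_j)}e^{-cu_j}$, with two exceptions. They may be within $u_j$ steps of each other, or both may be within $u_j$ steps of the prescribed nodes or chain. Positions that are this close to two different prescribed nodes are far apart by assumption.

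By the union bound, we can fix the closed walk so that for $j=1,2,3$,
\begin{equation}\label{spread}
\text{positions within $\dist^*$-distance $3w_j$ are at most $3u_j$ steps apart along it.}
\end{equation}
If a node is repeated, then by (\ref{spread}) and (Q1) the walk stays put between the two occurrences. So we have a directed cycle. Remove the unused parts of the trees, and let $B$ be the route of the cycle.

We verify $(*_j)$ by induction on $j$. Suppose that a cycle $Z$ violates it for $B$ and a family $\mathcal{B}$ of at most $j-1$ older blocks. By $(*_{j-1})$, the cycle $Z$ shares an edge with $B$. So it contains a path $Z'$ that has distinct ends on $B$, and no edge or inner vertex on $B$.

The ends of $Z'$ are within $\dist^*$-distance $w_j+2$. By (\ref{spread}), they are joined by a subpath of $B$ of length at most $4\kappa u_j$. This subpath and $Z'$ form a cycle, not in $\mathcal{B}$, with at most $w_j+4\kappa u_j\leq w_{j-1}$ edges outside $\mathcal{B}$. This contradicts $(*_{j-1})$.\done

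First close every chain into a block. Then, for each chain in turn, add $100$ \emph{extra} blocks as follows.

Choose a partner chain uniformly among those that have been chosen fewer than $L^{0.3}$ times, and whose home is at $\dist^*$-distance more than $L^{0.9}$ from the home of our chain. Only $o(q)$ chains are excluded. Take an unused node of $T_1$ in our home. Take another in the home of the partner, pointing in a uniformly random direction. Apply Claim \ref{close} to these two nodes.

Define a graph $\mathcal{E}$ on the $2q$ oriented homes. For each extra block, join the two orientations that agree with its prescribed nodes, and also join the two opposite orientations.

With positive probability, every set $S$ of $z\leq q$ vertices of $\mathcal{E}$ sends at least $z/4$ edges to its complement. Indeed, $S$ contains $z/2$ vertices from different homes. If it sends out fewer than $z/4$ edges, then $z/4$ of these vertices have all their $100$ choices inside $S$. This happens for some $S$ with probability at most
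\[
\sum_{z=1}^{q}\binom{2q}{z}2^z\left(\frac{1.01z}{2q}\right)^{25z}<1.
\]
Fix such an outcome. Let $H$ be the union of $F^*$ and the blocks, with the vertices of degree $2$ suppressed. Every interval meets a block, so $N\geq n/L$, and every rail comes from a path of length at most $4L^{0.4}$. Property (R1) is clear.

A walk violating (R2) contains a cycle of $\hat H$ with at most three long passages. This gives a cycle of $G^*$, other than a block, with $O(L^{0.7})$ edges outside three blocks. That contradicts $(*_3)$.

It remains to prove (R3). In each home fix a rail that meets it, and call its two states \emph{anchors}. We identify the anchors with the vertices of $\mathcal{E}$.

Every rail meets an interval, whose marked node lies on some chain. Move along this interval, then along the block of the chain, and then along its home. Lifting this path joins every state to an anchor by transitions. Each anchor serves at most $L^2$ states, and each transition is used for $O(1)$ anchors.

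Every edge of $\mathcal{E}$ also gives a path of transitions between its anchors, through the two homes and the extra block. Here we use that the states entering or leaving a block in the direction of its $F^*$-edges are connected to each other by transitions, and so are their reverses. Each transition lies on at most $L$ of these paths.

Let $b$ transitions join $S$ to its complement. Then $O(bL^2)$ states are separated by $S$ from their anchors. If there are at least $|S|/2$ such states, then $b=\Omega(|S|/L^2)$. Otherwise each side contains at least $|S|/(2L^2)$ anchors, and the expansion of $\mathcal{E}$ gives $b\geq|S|/(8L^3)$. Since $\Phi(S)=b/4$, (R3) follows.\done

\subsection{Choosing the settings}\label{subsec-settings}

\begin{lemma}\label{settings}
Let $H$ be as in Lemma \ref{blocks}. Then some choice of settings gives a Hamilton cycle of $H$.
\end{lemma}

\Proof Put $a=L^{0.1}$, $b=L^{0.2}$, $w=L^{0.3}$ and $t=L^{10}$. Distances between blocks and rails are measured in $\hat H$, which has maximum degree at most $L^2$ and at least $N/L^2$ vertices. Let $\bar K=(I+K)/2$. By (R3) and Lemma \ref{cheeger}, every entry of $\bar K^t$ is $(1+o(1))/N$.

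For $j\leq w/3$, at most one $K$-walk of $j$ steps joins two given states. Otherwise, follow one such walk from the point where the two diverge until it first meets the other, and return along the other. This contradicts (R2). Consequently, the entries of $\bar K^j$ are $e^{-\Omega(b)}$ for all $j\geq b/2$.

\medskip\noindent\emph{The gadget.} Label the vertices of a block cyclically as $0,p,q,1,2,\dots,2k-1$, and call $0,k,p,q$ its \emph{terminals}. Suppose that for $1\leq i<k$ the vertices $i$ and $2k-i$ are joined by disjoint paths outside the block.

Either setting then forms, with these paths, two \emph{strands} that cover all of their vertices. For the setting containing the edge $pq$, the strands join $p$ to $q$ and $0$ to $k$. For the other setting they join $0$ to $p$ and $q$ to $k$. Hence, if the strands lie on different cycles of a $2$-factor, then changing the setting merges these cycles.

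\medskip\noindent\emph{A tree of gadgets.} Take a complete binary tree with $Q=\Theta(N\exp(-L^{0.15}))$ vertices. Assign to each of its vertices an independent uniformly random block, called a \emph{tree block}. We wish to join the pairs $(i,2k-i)$ in each tree block. For each tree edge we also wish to join a terminal of one of its blocks to a terminal of the other, using no terminal twice.

For each such pair $(x,y)$, take an independent $\bar K$-walk of $3t$ steps. It starts at the state leaving $x$, and is conditioned to end at the state entering $y$. A \emph{position} is one of these walks together with a time. The \emph{formal distance} between positions is measured in time along the walks, with all ends at the same tree vertex identified. A pair of positions is \emph{bad} if their formal distance is at least $b$, but their rails are within distance $2a$.

At most $V=\exp(L^{0.11})$ states are within distance $2a$ of a given rail. By Lemma \ref{bridge}, a position is at a given state with probability at most $4L^2/N$. So two positions on walks with no common tree vertex form a bad pair with probability at most $4L^2V/N$.

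For any other pair, condition on the tree blocks. By Lemma \ref{bridge}, the pair is bad with probability at most $Ve^{-\Omega(b)}$, unless both positions are within $b/2$ steps of ends of their walks. In that case a bad pair requires the blocks of two different tree vertices to be within distance $2b$, and this has probability $n^{-1+o(1)}$.

Therefore the walks at a given tree vertex are involved in a bad pair with probability at most
\[
L^{O(1)}\left(Ve^{-\Omega(b)}+QV/N\right)=o(1/L).
\]
Delete all such tree vertices and their descendants. The tree has depth $O(L)$, so for some outcome a subtree with at least $Q/2$ vertices survives. Fix this outcome, keep only the blocks and walks of the subtree, and drop the steps that stay put.

A \emph{visit} is a vertex of the subtree, or a passage of a kept walk through a block. Suppose that the blocks of two visits are within distance $2a$. Since there are no bad pairs, the visits are joined along the kept walks by a non-backtracking walk in $\hat H$. This walk has at most $b+2$ edges, and at most one long passage, which is at a tree vertex. By (R2) we conclude:
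\begin{itemize}
\item[(i)] distinct visits have distinct blocks;
\item[(ii)] a $K$-walk that leaves a visited block, by a rail not on the kept walks, does not enter a visited block with any of its first $a$ rails;
\item[(iii)] at most $L^3$ visited blocks are within distance $2a$ of a given visited block.
\end{itemize}
For (ii), note that such a $K$-walk would complete a closed non-backtracking walk with at most two long passages.

By (i), we can fix the setting of each block that a kept walk passes through, so that it contains the edge used. Every tree block is now a gadget. It has at least one \emph{free} terminal, meaning one that lies on no kept walk.

\begin{clm}\label{hit}
The settings of the unvisited blocks can be chosen so that every cycle of the $2$-factor meets a tree block.
\end{clm}

\Proof Define a chain $K^*$ on the states whose rails are not on the kept walks. At an unvisited block it moves like $K$. At a block with a fixed setting it follows that setting. At a free terminal it \emph{bounces}, that is, it reverses its rail. This chain is doubly stochastic.

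Call a state \emph{critical} if it enters a visited block. Suppose that a $K^*$-walk is at a critical state after $j=\lfloor a/2\rfloor$ steps. By (ii) it was at no critical state before. So it is the unique $K$-walk with these ends, and it has probability $2^{-j}$. By (iii) at most $L^5$ critical states are within reach. Hence, from any start, the walk is critical at any given time from $a/2$ on with probability $e^{-\Omega(a)}$.

It follows that the lazy version of $K^*$ can be coupled with $\bar K$ between times $t$ and $2t$, with failure probability $o(1)$. So from any start, its law after $2t$ steps is within $o(1)$ of the uniform law in total variation. After $2tL$ steps it is then within $N^{-2}$ of its stationary law. In particular, it bounces within $2tL+1$ steps with probability $\Omega(Q/N)$. Put $\ell=\exp(L^{0.2})$. A $K^*$-walk makes $\ell$ steps without bouncing with probability at most $e^{-L}$.

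Next we bound the probability that the walk enters some block twice before it bounces. By (R2), the two entries are more than $w/2$ steps apart. Condition on the walk up to $w/3$ steps before the second entry. Each of the at most $L^2$ states entering the block can then be reached in at most one way. By (ii), that way has probability $e^{-\Omega(w)}$. So such a repetition occurs within $\ell$ steps with probability at most $\ell^2L^2e^{-\Omega(w)}=e^{-\Omega(w)}$.

Now choose the settings of the unvisited blocks uniformly and independently. Until it repeats a block or reaches a tree block, the walk along the resulting $2$-factor has the law of a $K^*$-walk. So, from any state, it avoids the tree blocks for $\ell$ steps with probability at most $p_0=e^{-\Omega(w)}$.

For each $K^*$-walk of $2\ell$ steps that avoids the tree blocks, consider the event that the $2$-factor contains it. This event involves at most $2\ell$ settings, and at least one by (ii).

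Fix a block. If an event involves its setting, then the walk has a state entering this block at some position. From this state it continues for $\ell$ steps in at least one direction. For a fixed state and position, the events are disjoint. So the probabilities of all events involving the block sum to at most $L^2(2\ell+1)p_0=o(1/\ell)$.

By Lemma \ref{lll} with $\theta=1/(2\ell)$, some choice avoids all the events. A cycle that misses the tree blocks also misses the kept walks, and going around it repeatedly would give one of the events.\done

Fix the settings given by Claim \ref{hit}. Its conclusion does not depend on the settings of the tree blocks, so we choose those to minimise the number of cycles. By minimality, the two strands of each gadget lie on the same cycle. Gadgets that are adjacent in the subtree are joined by a kept walk, so all gadgets lie on one cycle. By Claim \ref{hit} there is no other cycle.\done

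The Hamilton cycle in Lemma \ref{settings} contains every rail of $H$. By Lemma \ref{blocks} it therefore gives a Hamilton cycle of $G$. This proves Theorem \ref{general-thm}, and with it Theorem \ref{main-thm}.

\section{Cayley graphs and edge colourings}\label{sec-cayley}

It is a well-known open problem, closely related to a question of Lov\'asz, whether every connected Cayley graph on at least three vertices is Hamiltonian. Theorem \ref{main-thm} gives a positive answer for expanding Cayley graphs of bounded degree and large girth.

\begin{corol}\label{cayley}
For every $d\geq3$ and $h>0$ there is $g$ such that every $d$-regular Cayley graph with edge expansion at least $h$ and girth at least $g$ is Hamiltonian.
\end{corol}

\Proof By Cheeger's inequality, the second largest eigenvalue of the walk is bounded away from $1$. In the bipartite case the spectrum is symmetric. Otherwise, by a theorem of Biswas \cite{Bi}, the smallest eigenvalue is bounded away from $-1$ in terms of $d$ and $h$.\done

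\begin{corol}
\begin{enumerate}
\item For every $d\geq3$, every $d$-regular Ramanujan graph of sufficiently large girth is Hamiltonian. This covers all but finitely many of the graphs of each degree constructed in \cite{LPS,Mo}.
\item Let $S\subset SL_2(\mathbb{Z})$ be a finite set that freely generates a free group of rank at least two. For every sufficiently large prime $p$, the Cayley graph of $SL_2(\mathbb{F}_p)$ with respect to $S\cup S^{-1}$ is Hamiltonian.
\item Let $x,y$ be independent uniform elements of a finite simple group of Lie type of bounded rank. The Cayley graph with respect to $\{x^{\pm1},y^{\pm1}\}$ is Hamiltonian with probability tending to $1$ as the order of the group grows.
\end{enumerate}
\end{corol}

\Proof The first item is Theorem \ref{main-thm} with $\varepsilon=1-2\sqrt{d-1}/d$; the cited graphs have logarithmic girth. For the other two items we use Corollary \ref{cayley}. In the second, the graphs form an expander family by \cite{BG}, and their girth tends to infinity by freeness. In the third, the graph is an expander with high probability by \cite{BGGT}. Its girth exceeds any given constant with high probability, because a fixed non-trivial word is unlikely to vanish at $(x,y)$ \cite{DPSS}.\done

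Finally, a Hamilton cycle of a cubic graph has even length, and the remaining edges form a perfect matching. This gives the following contrast to Kochol's construction.

\begin{corol}
For every $\varepsilon>0$, every cubic $\varepsilon$-expander of sufficiently large girth is $3$-edge-colourable.
\end{corol}

Our proof gives only a very large value of $g$. It also uses the lower end of the spectrum in Lemma \ref{base}, so it does not cover graphs that are close to bipartite without being bipartite.

\end{document}
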